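# Rank two Kac–Moody groups over finite fields are linear or virtually simple

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caprace and Rémy proved virtual simplicity for certain twin tree lattices with non-trivial commutation relations. We treat trivial commutation relations. In particular, we determine exactly which rank two Kac–Moody groups over finite fields are virtually simple modulo their centre. All the others are linear modulo their centre.

## 1. Results

A *twin tree lattice* will mean a centre-free group $\Lambda$ generated by the finite root groups of a root group datum with infinite dihedral Weyl group. It acts on a twin tree $(T_+,T_-)$. Consider two conditions.

- **(i)** $[U_\phi,U_\psi]\ne1$ for some prenilpotent pair of roots, possibly equal.
- **(ii)** The root groups of a prenilpotent pair commute when their walls are sufficiently far apart.

Let $\tilde\Lambda_{m,n}(q)$ be the simply connected Kac–Moody group over $\mathbb F_q$ with Cartan matrix $\begin{pmatrix}2&-m\\-n&2\end{pmatrix}$. Let $\Lambda_{m,n}(q)$ be its quotient by its centre.

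### Previous results

Caprace and Rémy [CR12] proved that (i) and (ii) imply virtual simplicity. This covers $m>4$, $n=1$.

For $m,n\ge2$, condition (i) fails [Mo]. Some of these groups are residually finite, for instance when $m\equiv n\equiv2 \pmod{q-1}$. Caprace and Rémy ask whether each of them is residually finite or virtually simple. Morita and Rémy [MR] proved simplicity over $\overline{\mathbb F}_q$ when $mn>4$, and asked about finite fields. I know of no earlier example of a virtually simple twin tree lattice for which (i) fails.

### New results

We replace (i) by the following local hypothesis.

- **(L)** If $U_\alpha$ is abelian, then $\langle U_\alpha,U_{-\alpha}\rangle$ acts on the neighbours of the vertex $\partial\alpha$ as some $\mathrm{PSL}_2(q_\alpha)$ acts on its projective line.

By [HKS, Sh], this excludes only the local actions $\mathrm{AGL}_1(r)$ with $r\ge5$.

**Theorem A.** *Let $\Lambda$ be a twin tree lattice satisfying (ii) and (L). Exactly one of the following holds.*

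1. *$\Lambda$ has a simple subgroup of finite index.*
2. *Condition (i) fails, $T_+$ is the Bruhat–Tits tree of a rank one simple algebraic group $\mathbf G$ over a local field $F$, and $\Lambda$ acts on it as a subgroup of $\mathbf G(F)/\text{centre}$. In particular, $\Lambda$ is linear.*

**Theorem B.** *Let $m,n\ge2$ and $q=p^e$. Then $\Lambda_{m,n}(q)$ is virtually simple unless there are $i,j\in\mathbb Z/e$ with*
$$m\equiv p^i+p^j,\qquad n\equiv p^{-i}+p^{-j}\pmod{q-1}.\tag{$*$}$$
*If $(*)$ holds, then $\Lambda_{m,n}(q)$ is linear. It is then isomorphic to the elementary group $E_2$ over a skew Laurent polynomial ring $\mathbb F_q[z^{\pm1};\theta]$, modulo its centre.*

This answers the question of Caprace and Rémy.

**Corollary C.** *Let $m,n\ge2$ and $mn>4$.*

1. *$\Lambda_{m,n}(q)$ is virtually simple for every $q\ge mn$.*
2. *If $\Lambda_{m,n}(q)$ is virtually simple, then $\Lambda_{m,n}(q^s)$ is simple for all sufficiently large $s$.*

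We do not determine the index of the simple subgroup in general.

### Quoted results

Besides the basic theory of root group data and twin trees [AB, Ch. 8], [RT], we use three results.

**(Q1)** Every non-trivial normal subgroup of a twin tree lattice has finite index [CR09, Th. 18]. This rests on work of Bader and Shalom.

**(Q2)** A twin tree lattice that is not residually finite is virtually simple. This applies when (i) and (ii) hold [CR12, Theorem 1 and its proof].

**(Q3)** (Caprace–Grüninger [CG, Theorem 1.1 and the list following it].) Let $T$ be a thick locally finite tree and let $(W_\eta)_{\eta\in\partial T}$ be closed abelian subgroups of $\operatorname{Aut}T$. Suppose that each $W_\eta$ fixes $\eta$, is simply transitive on the other ends, and preserves the family under conjugation. Then the $W_\eta$ generate a closed subgroup $\mathbf G(F)/\text{centre}$, and $T$ is its Bruhat–Tits tree. Here $F$ is a non-Archimedean local field. Either $\mathbf G(F)=\mathrm{SL}_2(D)$ for a finite-dimensional division algebra $D$ over $F$, or $\mathbf G(F)$ is a quaternionic $\mathrm{SU}_2$ and $T$ is not regular.

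The new step is that residual finiteness implies the hypothesis of (Q3). Taking roots of a translation in finite quotients produces an extra identity (§4). A rigidity statement (§3) transfers this identity to the tree, where we pass to a limit (§5). The use of diagonal elements is inspired by the work of Serre [Se] and Vaserstein [Va] on $\mathrm{SL}_2$.

## 2. The twin tree

By (Q2), we may assume in §§2–5 that (i) fails and (L) holds.

The action of $\Lambda$ preserves types and a codistance $d^*$ between vertices of $T_+$ and $T_-$. If $d^*(v,v')>0$, then exactly one neighbour of $v$ has larger codistance to $v'$, and symmetrically. Number the standard twin apartment as $(v_i)_{i\in\mathbb Z}$, $(v'_i)_{i\in\mathbb Z}$, with $d^*(v_i,v'_j)=|i-j|$. Every pair of vertices in $T_+\times T_-$ is $\Lambda$-equivalent to some $(v_i,v'_j)$ with $i\in\{0,1\}$ and $j\ge i$.

Call the root groups $U_i,V_i$ $(i\in\mathbb Z)$. The group $U_i$ fixes $v_j$ for $j\le i$ and $v'_j$ for $j\ge i$. It is simply transitive on the neighbours of $v_i$ other than $v_{i-1}$, and on those of $v'_i$ other than $v'_{i+1}$. The group $V_i$ is the opposite root group, and $X_i=\langle U_i,V_i\rangle$.

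Let $N$ be the stabiliser of the twin apartment. Its pointwise stabiliser $H$ is finite and equals the stabiliser of $(v_0,v_1,v'_0,v'_1)$. Choose $s_i\in X_i\cap N$ acting as the reflection at $i$. Then $t=s_1s_0$ shifts indices by $2$.

Since (i) fails, the $U_i$ generate the abelian group $U=\bigoplus U_i$, and likewise $V=\bigoplus V_i$. We write $U_{\ge i}$, $U_{[i,j]}$ and so on for partial sums. By (L), each $U_i$ is elementary abelian. Put $B=H\langle t\rangle U$. Let $\infty$, $\omega$ and $\infty'$ be the ends $v_{-\infty}$, $v_{+\infty}$ and $v'_{+\infty}$.

Define heights on $T_+$ and $T_-$ by $b(uv_i)=i$ and $b'(uv'_i)=i$ for $u\in U$. The group $U_{<i}$ is simply transitive on $\{b=i\}$, and $U_{>j}$ is simply transitive on $\{b'=j\}$. Since $U_{\ge i}$ fixes $v_i$, the group $U$ has finitely many orbits on $\{b=i\}\times\{b'=j\}$, and only one if $j=i-1$.

**Lemma 1.** *(a) The stabiliser of $\infty$ in $\Lambda$ is $B$, and so is that of $\infty'$.*

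*(b) The stabiliser of $(v_i,v'_j)$ is $HU_{[i,j]}$ if $j>i$, and $X_iH$ if $j=i$.*

*Proof.* (a) Clearly $B$ fixes both ends. Let $g$ fix $\infty$. After multiplying by a power of $t$, we may assume that $g$ fixes $v_i$ for $i\ll0$. Then $g$ preserves $b$. It also preserves $b'$, because $d^*(v_i,v')=b'(v')-i$ for each $v'\in T_-$ and all $i\ll0$.

After multiplying by an element of $U$, we may assume that $g$ fixes $v_1$ and $v'_0$. As it preserves heights, it also fixes $v_0$ and $v'_1$. So $g\in H$. The argument for $\infty'$ is symmetric.

(b) If $j>i$, the stabiliser fixes successively $v_{i-1},v_{i-2},\dots$, by the codistance property. It therefore lies in $HU$, and so equals $HU_{[i,j]}$. For $j=i$, the group $X_i$ is transitive on the neighbours of $v'_i$, and the stabiliser of $(v_i,v'_i,v'_{i+1})$ is $HU_i$. ∎

The next lemma is a form of Tits' presentation; compare [AR].

**Lemma 2.** *Let $f_i:X_iH\to G$ $(i=0,1)$ be homomorphisms that agree on $H$. Suppose that $f_0(U_0)$ and $f_1(U_1)$ lie in an abelian subgroup normalised by $f_1(s_1)f_0(s_0)$. Then $f_0$ and $f_1$ extend to a homomorphism $\Lambda\to G$.*

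*Proof.* Since $N=H\langle s_0\rangle*_HH\langle s_1\rangle$, the $f_i$ define a homomorphism $f$ on $N$. The group $N/H$ permutes the root groups freely, with orbit representatives $U_0$ and $U_1$. So $f$ extends $N$-equivariantly to every root group, and it agrees with $f_i$ on $U_i$ and $V_i$. By hypothesis the groups $f(U_j)$ commute, so $f$ defines a homomorphism on $HU$.

The vertex stabiliser $\Lambda_{v_i}$ acts on $T_-$ with the ray $v'_i,v'_{i+1},\dots$ as fundamental domain. Lemma 1 and Bass–Serre theory give
$$\Lambda_{v_i}=X_iH*_{HU_i}HU_{\ge i}.$$
We obtain homomorphisms on $\Lambda_{v_0}$ and $\Lambda_{v_1}$. By equivariance, both agree with $f$ on $H$, $U_{\ge1}$ and $V_{\le0}$. These groups generate the stabiliser of the edge $\{v_0,v_1\}$, and $\Lambda$ is the amalgam of $\Lambda_{v_0}$ and $\Lambda_{v_1}$ over that stabiliser. ∎

Lemmas 1 and 2 do not use triviality of the centre. They therefore also apply to $\tilde\Lambda_{m,n}(q)$ for $m,n\ge2$.

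Fix a power $\tau=t^P$, $P\ge1$, that centralises $H$ and is inverted by every reflection in $N$. If $t^r$ centralises $H$, then $P=r|H|$ works.

By (Q1), $\Lambda$ acts faithfully on $T_+$. Bars will denote closures in $\operatorname{Aut}T_+$. The group $\bar U$, which we often write additively, consists of the series $\sum_{i\ge i_0}u_i$ with $u_i\in U_i$. The map $a\mapsto a\omega$ is a homeomorphism $\bar U\to\partial T_+\setminus\{\infty\}$. A non-trivial element of $\bar U$ fixes no end other than $\infty$.

Let $\zeta$ be conjugation by $\tau$ on $\bar U$. It is contracting, so $1-\zeta^d$ is invertible for $d\ge1$. The only element of $\bar U\tau^d$ fixing $a\omega$ is
$$a\tau^da^{-1}=\big((1-\zeta^d)a\big)\,\tau^d.\tag{1}$$
We also have:
$$\text{if $B_1\le B$ has finite index, then $B_1\cap U$ is dense in $\bar U$.}\tag{2}$$
Indeed, $B_1$ contains the normal closure in $B$ of some $\tau^d$. For $u\in U$ it therefore contains $(1-\zeta^{dk})u$, which tends to $u$ as $k\to\infty$.

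## 3. Cusps and rigidity

A *cusp* is an end $\xi=g\infty$ with $g\in\Lambda$. Put $B^\xi=gBg^{-1}$ and $U^\xi=gUg^{-1}$; these are well defined by Lemma 1. In particular $U^\omega=V$. The cusps include $U\omega$, so they are dense in $\partial T_+$.

**Lemma 3.** *For every cusp $\xi\ne\infty$, the group $B^\xi$ contains an element $u\tau^d$ with $u\in U$ and $d\ge1$. Hence $\xi=a\omega$ with $a=(1-\zeta^d)^{-1}u$.*

*Proof.* Write $\xi=g\infty$ and put $\xi'=g\infty'$. By Lemma 1, $\xi'\neq\infty'$. The function $\beta(v,v')=b'(v')-b(v)$ is $B$-invariant, and $B$ has finitely many orbits on each of its level sets. The same holds for $B^\xi$ and $\beta\circ g^{-1}$.

Let $w_i$ be the vertex of height $i$ on the line $(\infty,\xi)$, and let $w'_i$ be the vertex of height $i$ on $(\infty',\xi')$. Put $o_i=(w_i,w'_i)$. Both $b(g^{-1}w_i)$ and $b'(g^{-1}w'_i)$ decrease by $1$ when $i$ increases by $1$. So $\beta$ and $\beta\circ g^{-1}$ are both constant on the $o_i$.

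Hence there is a pair $o$ such that $o_i=g_io=k_io$ for infinitely many $i$, with $g_i\in B$ and $k_i\in B^\xi$. The stabiliser of $o$ is finite, so $g_i^{-1}k_i=g_j^{-1}k_j$ for some $i<j$. The element $g_jg_i^{-1}=k_jk_i^{-1}$ lies in $B\cap B^\xi$ and raises heights by $j-i$. A positive power of it has the required form. The last claim follows from (1). ∎

The next lemma adapts an argument of Vaserstein [Va].

**Lemma 4.** *Suppose that $\Delta\le\Lambda$ contains a finite index subgroup of $B$, and that $\Delta\not\le B$. Then $\Delta\cap B^\eta$ has finite index in $B^\eta$ for every cusp $\eta$.*

*Proof.* The set $S$ of cusps with this property contains $\infty$ and is $\Delta$-invariant. It therefore contains a second cusp, and by (2) it is dense. From now on we use only the density of $S$. After conjugating $\Delta$, it thus suffices to show that $\infty\in S$.

For $\xi=a_\xi\omega\in S\setminus\{\infty\}$, Lemma 3 gives an element $\gamma_\xi=a_\xi\tau^{d_\xi}a_\xi^{-1}\in\Delta\cap U\tau^{d_\xi}$ with $d_\xi\geq1$. Fix one such cusp $\xi_0$ and put $d=d_{\xi_0}$. The group $M=\Delta\cap U$ is normalised by $\gamma_{\xi_0}$, so it is a $\mathbb Z[\zeta^{\pm d}]$-module. It contains
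$$\gamma_\xi^{\,d}\,\gamma_{\xi_0}^{-d_\xi}=(1-\zeta^{dd_\xi})(a_\xi-a_{\xi_0}).$$

Let $p$ be one of the at most two primes dividing $|U_0||U_1|$. The $p$-part $U_{(p)}$ is a free $\mathbb F_p[\zeta^{\pm d}]$-module of finite rank. Its closure is the vector space over $\mathbb F_p((\zeta^d))$ with the same basis. The subspace spanned by $M_{(p)}$ is closed and contains the $p$-parts of all the $a_\xi-a_{\xi_0}$, which are dense. So $M_{(p)}$ has full rank, and hence finite index in $U_{(p)}$.

Thus $M\langle\gamma_{\xi_0}\rangle$ has finite index in $B$. ∎

**Lemma 5.** *An infinite abelian torsion subgroup $A\le\Lambda$ fixes exactly one end $\eta$ of $T_+$. This end is a cusp, and $A\cap U^\eta\ne1$.*

*Proof.* Choose a finite subgroup $A_0\le A$ of order greater than $|X_0H|$ and $|X_1H|$. It fixes a vertex of each tree. By Lemma 1 we may assume, after conjugation, that $A_0\le HU$. Then $A_0$ contains a non-trivial element of $U$. The only end fixed by this element is $\infty$, and $A$ centralises it. ∎

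Call $a\in\bar U$ *admissible* if, for every cusp $\xi$, the end $a\xi$ is a cusp and $a\bar U^\xi a^{-1}=\bar U^{a\xi}$. Products of admissible elements are admissible. As $\bar U$ is a torsion group, the admissible elements form a subgroup.

**Proposition 6.** *Let $G$ be any group containing $\Lambda$, let $g\in G$, and let $a\in\bar U$. Suppose that:*

- *$g$ centralises $U$;*
- *for some $d\ge1$, the element $u=(1-\zeta^d)a$ lies in $U$, and $g\tau^dg^{-1}=u\tau^d$;*
- *the group $\Delta=\Lambda\cap g^{-1}\Lambda g$ is not contained in $B$.*

*Then, for every $\gamma\in\Delta$, the element $g\gamma g^{-1}\in\Lambda$ acts on $T_+$ as $a\gamma a^{-1}$. Moreover, $a$ is admissible.*

*Proof.* Define the injective homomorphism $\varphi:\Delta\to\Lambda$ by $\varphi(\gamma)=g\gamma g^{-1}$. The group $\Delta$ contains $U\langle\tau^d\rangle$, and by (1), $\varphi$ agrees there with conjugation by $a$. In particular, Lemma 4 applies to $\Delta$.

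For each cusp $\xi$, the group $\varphi(\Delta\cap U^\xi)$ is therefore infinite, abelian and torsion. Let $\xi^*$ be the cusp that it fixes, by Lemma 5. Then
$$(\gamma\xi)^*=\varphi(\gamma)\,\xi^*\qquad(\gamma\in\Delta).\tag{3}$$

We claim that $\xi^*=a\xi$. This is clear for $\xi=\infty$, so let $\xi\ne\infty$. If $\xi^*=\infty$, then $\varphi(\Delta\cap U^\xi)$ meets $U$ non-trivially. This is impossible, since $\varphi$ is injective, is the identity on $U$, and $U^\xi\cap U=1$. By Lemma 3, some hyperbolic $\gamma\in U\langle\tau^d\rangle$ fixes $\xi$. By (3), $\varphi(\gamma)=a\gamma a^{-1}$ fixes $\xi^*$. Its only fixed ends are $\infty$ and $a\xi$, which proves the claim.

Now (3) says that $\varphi(\gamma)a$ and $a\gamma$ agree on all cusps. By density, $\varphi(\gamma)=a\gamma a^{-1}$.

Finally, $\varphi$ maps $\Delta\cap B^\xi$ into $B^{a\xi}$. The group $B^{a\xi}$ has a finite index subgroup whose torsion elements form $U^{a\xi}$, namely a conjugate of $U\langle\tau\rangle$. Hence some finite index subgroup $B_1\le\Delta\cap B^\xi$ satisfies $a(B_1\cap U^\xi)a^{-1}\le U^{a\xi}$. By (2), $a\bar U^\xi a^{-1}\le\bar U^{a\xi}$. Both groups are simply transitive on $\partial T_+\setminus\{a\xi\}$, so they are equal. ∎

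## 4. Finite quotients

**Lemma 7.** *Suppose that $\Lambda$ is residually finite. Then there are an infinite set $\mathcal L$ of primes and an embedding of $\Lambda$ in a product of finite groups, such that the order of $\tau$ in each factor is divisible by no prime in $\mathcal L$.*

*Proof.* For $r\geq0$, apply Lemma 2 with $f_0$ the inclusion and $f_1$ conjugation by $\tau^r$. These agree on $H$, and $f_1(s_1)f_0(s_0)=\tau^{2r}t$ normalises $U$. We obtain an endomorphism $\sigma_r$ of $\Lambda$ with
$$\sigma_r(\tau)=\tau^{1+2rP}.$$

Let $\Pi$ be the set of primes dividing the order of $\tau$ in some finite quotient. If $\Pi$ is finite, take its complement as $\mathcal L$ and use all finite quotients.

Otherwise, choose an infinite set $\mathcal L\subset\Pi$ of primes not dividing $2P$, with $\Pi\setminus\mathcal L$ infinite. For each finite quotient map $\pi$, write the order of $\pi(\tau)$ as $\nu_1\nu_2$, where $\nu_1$ is its $\mathcal L$-part. Choose $r$ divisible by $\nu_2$ with $1+2rP\equiv0\pmod{\nu_1}$. Then $\pi\sigma_r(\tau)$ has order $\nu_2$. These orders are unbounded, so the product of the maps $\pi\sigma_r$ has infinite image. It is injective by (Q1). ∎

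Fix $i\in\mathbb Z$, an element $1\ne u\in U_i$, and $d\ge1$. Let $p$ be the order of $u$, which is prime, and put $\delta=\tau^d$.

The root group axioms give $u^*,u^{**}\in V_i$ such that $s=u^*uu^{**}$ is a reflection in $N$. The equalities $u^*=u^{**}=sus^{-1}$ hold in the local action $\mathrm{PSL}_2$. They therefore hold in $V_i$, which acts faithfully on the neighbours of $v_i$. It follows that
$$s=u^*uu^*=uu^*u.$$

Define injective homomorphisms $x:\mathbb F_p[z^{\pm1}]\to U$ and $y:\mathbb F_p[z^{\pm1}]\to V$ by
$$x(z^k)=\delta^ku\delta^{-k},\qquad y(z^k)=\delta^{-k}u^*\delta^k.$$
They extend continuously to maps from $\mathbb F_p((z))$ to $\bar U$ and $\bar V$. We have
$$\delta x(f)\delta^{-1}=x(zf),\qquad \delta y(f)\delta^{-1}=y(z^{-1}f).$$
Conjugation by $s$ inverts $\delta$ and exchanges $x(f)$ with $y(f)$. Write $[k]_w=1+w+\dots+w^{k-1}$.

**Lemma 8.** *Consider a homomorphism from $\Lambda$ to a finite group $Q$ in which $\tau$ has order $\nu$. Regard $x$ and $y$ as maps from $R=\mathbb F_p[z]/(z^\nu-1)$ to $Q$. Let $\ell$ be a prime not dividing $p\nu$, and put $c=[\ell]_z$. Then $c$ is a unit of $R$, and in $Q$*
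$$x(c^{-1})\;y\big((1-z^\ell)^2\big)\;x(-c^{-1})=y(-c)\;x\big((1-z)^2\big)\;y(c).\tag{4}$$

*Proof.* For $f,g\in R$, let $E(f,g,j)$ denote the relation
$$x(f)y(g)=\delta^jy(g)x(f)\delta^j$$
in $Q$. It has the two equivalent forms
$$y(g)\,\big(x(f)\delta^j\big)\,y(g)^{-1}=\delta^{-j}x(f),\qquad x(f)\,\big(y(g)\delta^{-j}\big)\,x(f)^{-1}=\delta^jy(g).$$
Raising these to the $k$-th power shows that
$$E(f,g,j)\ \Longrightarrow\ E\big([k]_{z^j}f,\,g,\,jk\big)\ \text{ and }\ E\big(f,\,[k]_{z^j}g,\,jk\big).$$

Choose $\ell'>0$ with $\ell\ell'\equiv1\pmod{p\nu}$. In $R$ we have $c\,[\ell']_{z^\ell}=[\ell\ell']_z=1$, so $c$ is a unit. Apply the second implication with $k=\ell$, and then the first with $k=\ell'$. Since $\delta^{\ell\ell'}=\delta$ in $Q$, we get
$$E(f,g,1)\ \Longrightarrow\ E(c^{-1}f,\,cg,\,1).\tag{5}$$

An element $w$ inverts $\delta$ if and only if $\delta w\delta=w$. We have
$$\delta\,x(f)y(g)x(f)\,\delta=x(zf)\,\delta y(g)\delta\,x(z^{-1}f),$$
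$$\delta\,y(g)x(f)y(g)\,\delta=y(z^{-1}g)\,\delta x(f)\delta\,y(zg).$$
Rearranging gives two criteria:

- $x(f)y(g)x(f)$ inverts $\delta$ if and only if $E\big((1-z)f,\,g,\,1\big)$ holds;
- $y(g)x(f)y(g)$ inverts $\delta$ if and only if $E\big(f,\,(1-z)g,\,1\big)$ holds.

Both relations hold for $f=g=1$, because $s$ inverts $\delta$. Put $X=x(c^{-1})$ and $Y=y(c)$. By (5), both $w=XYX$ and $w'=YXY$ invert $\delta$.

Conjugating $\delta$ by the element $wY=Xw'$ gives $w(Y\delta Y^{-1})w^{-1}=X\delta^{-1}X^{-1}$. Multiplying on the right by $\delta$, we get
$$w\,y\big((1-z^{-1})c\big)\,w^{-1}=x\big((1-z^{-1})c^{-1}\big).$$
The set of $f\in R$ with $w\,y(c^2f)\,w^{-1}=x(f)$ is an additive subgroup. Conjugation by $\delta$ shows that it is an ideal. It contains $(1-z^{-1})c^{-1}$, and hence $f=(1-z)^2$. Since $X$ commutes with $x(f)$, we obtain $X\,y(c^2f)\,X^{-1}=Y^{-1}x(f)\,Y$, which is (4). ∎

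## 5. Proof of Theorem A

The two alternatives exclude each other, because $\Lambda$ is infinite and finitely generated linear groups are residually finite. By (Q2), we may assume that $\Lambda$ is residually finite. Take $\mathcal L$ and an embedding $\Lambda\le G$ in a product of finite groups, as in Lemma 7.

**Step 1: identity (4) holds on the tree.** Fix $u,d,x,y$ as in §4. Let $\ell\in\mathcal L\setminus\{p\}$ and $c=[\ell]_z$. Let $g\in G$ have the component $x(c^{-1})$ in each finite factor. Let $a=x(c^{-1})\in\bar U$, where now $c$ is inverted in $\mathbb F_p((z))$.

The element $g$ centralises $U$. Since $(1-z^\ell)c^{-1}=1-z$, we have
$$g\delta^\ell g^{-1}=x(1-z)\,\delta^\ell,\qquad (1-\zeta^{d\ell})a=x(1-z).$$
By Lemma 8, $g$ conjugates $y((1-z^\ell)^2)$ to the right side of (4), which lies in $\Lambda$. The element $y((1-z^\ell)^2)$ is a non-trivial element of $V$, so it is not in $B$. Proposition 6 now shows that (4) holds in $\operatorname{Aut}T_+$, with $c^{-1}\in\mathbb F_p((z))$.

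**Step 2: pass to the limit.** Let $\ell\to\infty$ in $\mathcal L$. Then $c\to(1-z)^{-1}$ in $\mathbb F_p((z))$. Take the limit in (4) and conjugate by $s$:
$$y(1-z)\,x(1)\,y(z-1)=x\Big(\frac{-1}{1-z}\Big)\;y\big((1-z)^2\big)\;x\Big(\frac1{1-z}\Big).$$
The left side lies in $\Lambda$. So Proposition 6 applies again, now with $G=\operatorname{Aut}T_+$ and
$$g=a=x\big(-(1-z)^{-1}\big)=-(1-\zeta^d)^{-1}u.$$
This element is therefore admissible.

The root element $u$ and the integer $d$ were arbitrary. Hence every element of $(1-\zeta^d)^{-1}U$ is admissible, for every $d\ge1$. By Lemma 3,
$$\bar U^{a\omega}=a\bar Va^{-1}\quad\text{whenever $a\in\bar U$ and $a\omega$ is a cusp.}\tag{6}$$

**Step 3: the boundary is a Moufang set.** Put $W_\infty=\bar U$, and $W_{a\omega}=a\bar Va^{-1}$ for all $a\in\bar U$. Each $W_\eta$ is closed and abelian, fixes $\eta$, and is simply transitive on the other ends. The family is invariant under $\bar U$. By (6), $W_\xi=\bar U^\xi$ for every cusp $\xi$.

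The element $s_0$ exchanges $W_\infty$ and $W_\omega$. For $0\ne a\in\bar U$, define $a'$ by $s_0a\omega=a'\omega$. It depends continuously on $a$. The equality $s_0W_{a\omega}s_0^{-1}=W_{a'\omega}$ says that $a'^{-1}s_0a$ normalises the closed group $\bar V$. This is a closed condition on $a\in\bar U\setminus\{0\}$. It holds whenever $a\omega$ is a cusp, so it holds for all $a\neq0$.

The family is thus invariant under $\langle\bar U,s_0\rangle$, which contains every $W_\eta$. So (Q3) applies. Since $\Lambda=\langle U,V\rangle$, alternative 2 holds. ∎

In alternative 2, the groups $\bar U$ and $\bar V$ are the unipotent radicals of the stabilisers of $\infty$ and $\omega$. Indeed, they are contracted by $\tau$ and $\tau^{-1}$, so they lie in these radicals, and equality follows from simple transitivity. In particular, all root groups are $p$-groups for a single prime $p$. Hence a lattice as in Theorem A whose two classes of root groups have coprime orders is virtually simple.

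## 6. Kac–Moody groups

Let $m,n\ge2$, and put $\tilde\Lambda=\tilde\Lambda_{m,n}(q)$ and $\Lambda=\Lambda_{m,n}(q)$. Condition (i) fails, while (ii) and (L) hold.

In $\tilde\Lambda$, identify $X_0$ and $X_1$ with $\mathrm{SL}_2(q)$ so that $U_i$ consists of the matrices $x_i(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix}$. Put $h_i(a)=\operatorname{diag}(a,a^{-1})\in X_i$. Then $X_iH=X_i\rtimes h_{1-i}(\mathbb F_q^\times)$. The group $U_1$ belongs to one simple root and $U_0$ to the negative of the other. So, up to exchanging $m$ and $n$, which does not affect $(*)$,
$$h_0(a)x_1(c)h_0(a)^{-1}=x_1(a^mc),\qquad h_1(a)x_0(c)h_1(a)^{-1}=x_0(a^nc).\tag{7}$$
On $V_1$ and $V_0$ these elements act by the inverse scalars.

Condition $(*)$ says that there are $\phi,\psi\in\operatorname{Aut}\mathbb F_q$ with
$$a^m=\phi(a)\psi(a),\qquad a^n=\phi^{-1}(a)\psi^{-1}(a)\qquad(a\in\mathbb F_q^\times).\tag{8}$$

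### Proof of Theorem B

**If $\Lambda$ is not virtually simple, then (8) holds.** The tree $T_+$ is regular. By §5 and (Q3), we have $\Lambda\le\mathrm{PSL}_2(D)$, with $\bar U$ and $\bar V$ the upper and lower unitriangular groups. Identify $\bar U$ with $D$.

Write $x_i(a)=\alpha_i(a)\varpi_i$, where $\varpi_i=x_i(1)$. The map $\alpha_i:\mathbb F_q\to D$ is additive and $\alpha_i(1)=1$. For $r\in D^\times$, the unique element of $\bar Vr\bar V$ exchanging $\infty$ and $\omega$ is
$$\mu(r)=\begin{pmatrix}0&r\\-r^{-1}&0\end{pmatrix}.$$
The same calculation in $X_i$ gives $h_i(a)=\mu(x_i(a))\,\mu(x_i(1))^{-1}$. So $h_i(a)$ acts on $D$ by
$$r\longmapsto\alpha_i(a)\,r\,\varpi_i^{-1}\alpha_i(a)\varpi_i.\tag{9}$$

Since $h_i(a)$ acts on $U_i$ by $a^2$, we get $\alpha_i(a^2c)=\alpha_i(a)\alpha_i(c)\alpha_i(a)$. Thus $\alpha_i$ preserves powers, and its non-zero values are roots of unity. Let $\bar\alpha_i$ be its reduction to the finite residue field of $D$. Then $\bar\alpha_i(a^2c)=\bar\alpha_i(a^2)\bar\alpha_i(c)$. Every element of $\mathbb F_q$ is a sum of squares, so $\bar\alpha_0$ and $\bar\alpha_1$ are field embeddings. They have the same image, the unique subfield of order $q$.

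Let $\vartheta$ be the automorphism of the residue field induced by conjugation by $\varpi_1\varpi_0^{-1}$. By (7) with $c=1$ and (9),
$$\bar\alpha_1(a^m)=\bar\alpha_0(a)\cdot\vartheta\bar\alpha_0(a),\qquad \bar\alpha_0(a^n)=\bar\alpha_1(a)\cdot\vartheta^{-1}\bar\alpha_1(a).$$
This is (8), with $\phi=\bar\alpha_1^{-1}\bar\alpha_0$ and $\psi=\bar\alpha_1^{-1}\vartheta\bar\alpha_0$.

**If (8) holds, then $\Lambda$ is linear.** The model comes from the skew Laurent series in Grüninger's classification, recalled in [CG, §2.3]. Put $\theta=\psi\phi^{-1}$ and $\mathcal R=\mathbb F_q[z^{\pm1};\theta]$, where $za=\theta(a)z$. Map $X_0$ and $X_1$ to $\mathrm{GL}_2(\mathcal R)$ by
$$f_0(g)=\phi(g),\qquad f_1(g)=\operatorname{diag}(1,z^{-1})\,g\,\operatorname{diag}(1,z).$$
Then $f_1(h_1(a))=\operatorname{diag}(a,\theta^{-1}(a)^{-1})$. The identities
$$\phi(a)\,cz\,\phi(a)=a^mcz,\qquad a\,\phi(c)\,\theta^{-1}(a)=\phi(a^nc)$$
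show that the relations (7) are preserved. The same computation with inverse scalars applies to $V_1$ and $V_0$. So $f_0$ and $f_1$ extend compatibly to $X_0H$ and $X_1H$.

With $s_i=\begin{pmatrix}0&1\\-1&0\end{pmatrix}\in X_i$, we have $f_1(s_1)f_0(s_0)=\operatorname{diag}(-z,-z^{-1})$. This normalises the upper unitriangular group. Lemma 2 gives a homomorphism $\tilde\Lambda\to\mathrm{GL}_2(\mathcal R)$, whose image is $E_2(\mathcal R)$.

The induced surjection $\Lambda\to E_2(\mathcal R)/\text{centre}$ has infinite image, so it is an isomorphism by (Q1). The target acts faithfully by conjugation on $M_2(\mathcal R)$, which is a free module of finite rank over the central subring $\mathbb F_p[z^{\pm e}]$. Hence $\Lambda$ is linear. ∎

For example, $\Lambda_{3,5}(8)$ is linear, although its Cartan matrix is not congruent to an affine one modulo $7$. Over a prime field, $(*)$ reads $m\equiv n\equiv2\pmod{p-1}$.

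### Proof of Corollary C

(1) Suppose that $q\ge mn$ and that $(*)$ holds with $0\le i\le j<e$. Represent $-i$ and $-j$ also in $[0,e)$. Both sides of each congruence then lie in $[2,q]$, so both congruences are equalities. If $j>0$, then $mn>p^jp^{e-j}=q$. If $j=0$, then $mn=4$. Both are impossible.

(2) We use the torus as in [MR]. The finite quotients of $\tilde\Lambda_{m,n}(q)$ have bounded order, and we may choose $t$ in this group. So there is $k\ge1$, independent of $s$, such that $t^k$ lies in every finite index normal subgroup $K$ of $\tilde\Lambda_{m,n}(q^s)$.

Let $\gamma_i$ be the real root belonging to $U_i$. For $h\in H$, the element $t^{-k}ht^kh^{-1}\in K$ acts on $U_i$ by the scalar $\gamma_{i+2k}(h)\gamma_i(h)^{-1}$. The Cartan matrix is invertible, so the non-zero vector $\gamma_{i+2k}-\gamma_i$ pairs non-trivially with a simple coroot. For all large $s$ and each $i\in\{0,1\}$, we can therefore choose $h$ so that this scalar is not $1$.

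Taking commutators with $U_i$ gives $K\cap U_i\ne1$. Since $q^s\ge4$, it follows that $K$ contains $X_0$ and $X_1$, so $K$ is the whole group. By (Q1), $\Lambda_{m,n}(q^s)$ is simple. ∎
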